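\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,cite}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Height fluctuation, shock motion and cutoff for the open KPZ equation on a long interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the KPZ equation on $[0,L]$ with boundary parameters $u,v$ when time and $L$ are both large. Using the Clark--Ocone formula and estimates that are uniform in time and in $L$, we prove a quantitative central limit theorem for the height in every phase. The diffusion constant tends to $|u\wedge v|$ in the high and low density phases and drops to $2|u|/3$ on the coexistence line $u=v<0$. On that line we find the non-Gaussian scaling limit at times of order $L^2$, for general initial data. The shock converges to a reflected Brownian motion, which also determines the limiting total variation distance to equilibrium. In the high and low density phases we prove cutoff at an explicit time.
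\end{abstract}

\noindent{\it Running head:} Open KPZ on a long interval.

\section{Introduction}

Fix $u,v\in\R$ and, for $L\ge1$, let $Z$ solve the parabolic Anderson model with Robin boundary conditions
\begin{equation}\label{PAM}
\begin{cases}
\partial_tZ=\tfrac12\partial_x^2Z+\tfrac1{24}Z+Z\eta,\qquad t>0,\ x\in[0,L],\\
\partial_xZ(t,0)=(u-\tfrac12)Z(t,0),\quad \partial_xZ(t,L)=-(v-\tfrac12)Z(t,L),
\end{cases}
\end{equation}
where $\eta$ is space-time white noise and $Z(0)$ is continuous and positive. If $G$ is the kernel of the equation without noise, \eqref{PAM} means that
\begin{equation}\label{mild}
Z(t,x)=\int_0^LG_t(x,y)Z(0,y)\,\d y+\int_0^t\!\int_0^LG_{t-s}(x,y)Z(s,y)\,\eta(\d s\,\d y).
\end{equation}
The height $h=\log Z$ solves the \emph{open KPZ equation} of Corwin and Shen \cite{CS}, shifted by $t/24$ for convenience. The profile $h(t,\cdot)-h(t,0)$ is a Markov process with a unique invariant law $\pi$; see \cite{KnM,Par}.

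Reflection of the interval exchanges $u$ and $v$, so we state the theorems for $u\le v$. There are three cases: the \emph{maximal current phase} $u\ge0$, the \emph{high/low density phase} $u<0$, $u<v$, and the \emph{coexistence line} $u=v<0$. In the last two cases we write
\[
a=-u,\qquad b=\max(-v,0).
\]

Our first result describes the coexistence line. Let $B_0,B_1$ be independent standard Brownian motions and let $|y_0-y_1|\le a$. The Skorokhod problem on an interval provides unique continuous nondecreasing processes $\ell_0,\ell_1$, starting at $0$, such that
\begin{equation}\label{Y}
Y_i=y_i+\sqrt a\,B_i+\ell_i,\qquad |Y_0-Y_1|\le a,\qquad \ell_i\text{ grows only when }Y_i=Y_{1-i}-a.
\end{equation}
Put $x_0=0$ and $x_1=L$.

\begin{theorem}\label{th:shock}
Let $u=v=-a<0$. Suppose that the initial data are independent of $\eta$ and that
\begin{equation}\label{init}
\Big(\frac1L\log\int_0^L\e^{h(0,x)-a|x-x_i|}\,\d x\Big)_{i=0,1}\longrightarrow(y_0,y_1)\quad\text{in law as }L\to\infty.
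\end{equation}
Then, in law for locally uniform convergence on $(0,\infty)\times[0,1]$,
\begin{equation}\label{limit}
\frac{h(L^2t,Lx)-a^2L^2t/2}{L}\longrightarrow\max\big\{Y_0(t)-ax,\ Y_1(t)-a(1-x)\big\}.
\end{equation}
The minimizer $S=\frac12+\frac{Y_0-Y_1}{2a}$ of the limit, which is the position of the shock, is a Brownian motion with variance $1/(2a)$ per unit time, reflected at $0$ and $1$.
\end{theorem}

Condition \eqref{init} is only a normalization: after adding constants, every sequence of initial data satisfies it along a subsequence. The limit is not Gaussian, since $Y_0-Y_1$ is bounded.

A diffusing shock is the central prediction of the domain wall theory of open driven systems; see Derrida, Evans and Mallick \cite{DEM} and Kolomeisky et al.\ \cite{KSKS}. For the open exclusion process, exact shock dynamics are known on special parameter manifolds \cite{Sch}, and the stationary shock is known to be uniformly distributed \cite{WWY}. For the KPZ equation, Dunlap, Gu and Komorowski \cite{DGK} found the order of the height variance on a large torus. Gu and Komorowski \cite[Section 1]{GK} then raised the problem of proving a central limit theorem for the open equation and of finding the large $L$ behavior of its diffusion constant, as a function of the boundary parameters. Contreras Hip, Das and Zitridis \cite{CDZ} obtained the order of the variance in the maximal current phase. Barraquand and Le Doussal \cite{BL25} computed the large time cumulants by methods of theoretical physics, and Gu and Tao \cite{GT} studied the variance on the half-line. To our knowledge, no limit law for the height was known in any phase when $t$ and $L$ grow together.

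Let $d_{\rm W}$ denote the Wasserstein distance, that is, the supremum of $|\E\psi(X)-\E\psi(Y)|$ over $1$-Lipschitz functions $\psi$. If $h(0,\cdot)$ has law $\pi$, then $\E h(t,0)=\gamma_Lt$ for a constant $\gamma_L$.

\begin{theorem}\label{th:CLT}
Let $u\le v$ and let $h(0,\cdot)$ have law $\pi$. The limit $\sigma_L^2=\lim_{t\to\infty}t^{-1}\Var h(t,0)$ exists in $(0,\infty)$. Set
\[
\tau_L=L/\sigma_L^2\ \text{ if }u\ge0,\qquad \tau_L=1\ \text{ if }u<0,\ u<v,\qquad \tau_L=L^2\ \text{ if }u=v<0.
\]
There is $C=C(u,v)$ such that, for all $L\ge1$ and $t>0$, we have $|\sqrt{\Var h(t,0)}-\sigma_L\sqrt t|\le C\sigma_L\sqrt{\tau_L}$ and
\begin{equation}\label{rate}
d_{\rm W}\Big(\frac{h(t,0)-\gamma_Lt}{\sigma_L\sqrt t}\,,\,{\rm N}(0,1)\Big)\le C\Big(\frac{\tau_L}{t}\Big)^{1/4}\qquad\text{if }t\ge\tau_L.
\end{equation}
Moreover, as $L\to\infty$,
\begin{equation}\label{sigma}
\sigma_L^2\to a\quad\text{if }u<0,\ u<v,\qquad\qquad\sigma_L^2\to\tfrac23a\quad\text{if }u=v<0.
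\end{equation}
\end{theorem}

The last theorem concerns the approach to equilibrium. Let $d_L(t)$ be the supremum, over continuous initial heights, of the total variation distance between $\pi$ and the law of $h(t,\cdot)-h(t,0)$.

\begin{theorem}\label{th:mix}
The following hold as $L\to\infty$.
\begin{itemize}
\item[(1)] Let $u<0$, $u<v$ and $t_L=4aL/(a^2-b^2)$. For every $\eps\in(0,1/2)$,
\[
d_L(t_L-L^{1/2+\eps})\to1\qquad\text{and}\qquad d_L(t_L+L^{1/2+\eps})\to0.
\]
\item[(2)] Let $u<v<0$ and $s_L^2=8L/[(a+b)(a-b)^3]$. For every $z\in\R$,
\[
d_L(t_L+zs_L)\to\P({\rm N}(0,1)>z).
\]
\item[(3)] Let $u=v<0$. For every $t>0$,
\[
d_L(L^2t)\to d(t):=\int_0^1\Big|\sum_{n\ge1}\e^{-\pi^2n^2t/(4a)}\cos(n\pi x)\Big|\,\d x.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The factor $2/3$ in \eqref{sigma} is the one found in \cite{DEM} for the totally asymmetric exclusion process (TASEP). For $u,v\ge0$ and $L=t^\alpha$ with $\alpha<2/3$, it is proved in \cite{CDZ} that $\Var h(t,0)$ has order $t^{1-\alpha/2}$. Then $\Var h(t,0)/L\to\infty$, so $t/\tau_L\to\infty$ and \eqref{rate} gives Gaussian fluctuation in that whole range. We do not compute $\sigma_L$ or $d_L$ in the maximal current phase, and we do not claim that the exponent $1/4$ is sharp.
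\end{remark}

\begin{remark}
For fixed $L$, exponential decay of $d_L$ is due to Parekh \cite{Par}. For open TASEP, Elboim and Schmid \cite{ES} proved cutoff in the high and low density phases, and mixing in a time of order $N^2$ on the coexistence line, where $N$ is the number of sites; see also \cite{GNS}. Parts (2) and (3) of Theorem \ref{th:mix} identify the limiting profile as well as the time scale.
\end{remark}

Our starting point is the method that Pu \cite{Pu} used for spatial averages of the parabolic Anderson model on $[0,L]$ at bounded times. One writes the observable as a stochastic integral, bounds Malliavin derivatives uniformly in $L$, and feeds these bounds into covariance inequalities and Stein's method. The bounds in \cite{Pu} come from Picard iteration and deteriorate with time. For the logarithm of the solution, the Malliavin derivative is a probability density with an explicit stationary law, as observed in \cite{DGK}, and this allows estimates that are also uniform in time. We show in this way that each attracting boundary produces a Brownian motion. We then pair $Z$ with two backward solutions, each of which is attracted by only one boundary. The two pairings are nondecreasing, and their logarithms become the reflection terms in \eqref{Y}.

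Section \ref{sec:pre} contains the Clark--Ocone representation and the uniform estimates. Section \ref{sec:asy} treats the boundary heights and the propagator for large $L$. The theorems are proved in Section \ref{sec:proof}, and the Appendix collects the lemmas on the propagator that are used along the way.

Throughout, $\|\cdot\|_p$ is the norm of $L^p(\Omega)$, $\la\cdot,\cdot\ra$ is the inner product of $L^2[0,L]$, and $\osc=\max-\min$. Constants $c,C$ may depend on fixed parameters such as $u,v,p,\eps$, but not on $L$ or on time. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-p})$ for every $p$. The symbols $O_\P$ and $o_\P$ denote bounds in probability. We often drop the index of $\gamma_L$ and $\sigma_L$.

\section{Preliminaries}\label{sec:pre}

\subsection{The propagator and the invariant law}

In this section $u,v$ are arbitrary. Let $P_{t,s}(x,y)=P^{u,v}_{t,s}(x,y)$ be the solution of \eqref{PAM} at $(t,x)$ started from $\delta_y$ at time $s$. The same noise is used for all $u,v$. This kernel is continuous and strictly positive for $s<t$, depends only on the noise in $[s,t]$, and satisfies $P_{t,r}P_{r,s}=P_{t,s}$; see \cite{CS,Par}. A \emph{forward solution} satisfies $Z(t)=P_{t,s}Z(s)$, and a \emph{backward solution} satisfies $\hat Z(s)=P_{t,s}^*\hat Z(t)$. Both are taken continuous and positive. Since $G$ is symmetric, time reversal of the noise exchanges the two notions.

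The law $\pi$ is explicit. Let $B,B'$ be independent standard Brownian motions and let $X=B'-B$. For all $u,v\in\R$, $\pi$ is the law of $B$ under the probability measure with density proportional to
\begin{equation}\label{pi}
\Big(\int_0^L\e^{X(x)}\,\d x\Big)^{-u}\Big(\int_0^L\e^{X(x)-X(L)}\,\d x\Big)^{-v}.
\end{equation}
This description comes from \cite{CK,BKWW,BL22}; a proof for all parameters is given by Dunlap, Gu and Rosati \cite{DGR}. When $v=-u$, $\pi$ is the law of Brownian motion with drift $u$.

A forward or backward solution is called \emph{stationary} if the logarithm of its datum is an independent sample of $\pi$. At each time, a stationary forward solution and a stationary backward solution are independent.

\subsection{Clark--Ocone formula}

Let $D$ be the Malliavin derivative with respect to $\eta$, and let $\mathcal F_s$ be generated by the initial data and the noise up to time $s$. For $F\in\mathbb D^{1,2}$ and adapted square integrable $\xi$,
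\begin{equation}\label{CO}
F=\E[F\mid\mathcal F_0]+\iint\E[D_{s,y}F\mid\mathcal F_s]\,\eta(\d s\,\d y),\qquad
\E\Big[F\iint\xi\,\d\eta\Big]=\E\int\la D_sF,\xi_s\ra\,\d s;
\end{equation}
see \cite{Nua}. Let $f,g$ be independent samples of $\pi$. For $\phi\in C[0,L]$, put
\[
\rho[\phi]=\frac{\e^{\phi}}{\int_0^L\e^{\phi}},\qquad\Psi(\phi)=\E\log\la\e^\phi,\e^g\ra,\qquad\Phi(\phi)=\E\rho[\phi+g].
\]
We shall use the three quantities
\[
\sigma^2=\E\la\Phi(f),\Phi(f)\ra,\qquad
\kappa_p=\big\|\log\la\e^f,\e^g\ra-\E\log\la\e^f,\e^g\ra\big\|_p,\qquad
\omega=\big\|\sup|f-\E f|\big\|_4.
\]
They are finite, because the weight \eqref{pi} has all moments. Clearly $\sigma^2\ge1/L$ and $\kappa_4\le4\omega$. Part (2) below shows that this $\sigma^2$ is the one in Theorem \ref{th:CLT}. Part (1) is due to \cite{DGK} on the torus and was adapted to the interval in \cite{CDZ}.

\begin{proposition}\label{pr:CO}
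For a solution $h$ with initial height $\phi$, let $M_t=\int_0^t\int_0^L\Phi(h(s))(y)\,\eta(\d s\,\d y)$.
\begin{itemize}
\item[(1)] $\Psi(h(t))-\Psi(\phi)-\gamma t=M_t$.
\item[(2)] There is a centered function $N_t$ of the noise in $[0,t]$ such that $\|M_t-N_t\|_2\le2\omega$ for every $\phi$. In the stationary case, $\E M_t^2=\sigma^2t$ and
\begin{equation}\label{approx}
\|M_t-N_t\|_p\le2\kappa_p,\qquad\|h(t,0)-\gamma t-M_t\|_p\le2\kappa_p.
\end{equation}
\item[(3)] In the stationary case, $\|M_t\|_4\le C(\sigma\sqrt t+\omega)$ with a universal constant $C$.
\item[(4)] Fix $\Delta>0$, and let $N^{(j)}$ be $N_\Delta$ evaluated at the noise in $[(j-1)\Delta,j\Delta]$. These variables are i.i.d., and in the stationary case
\begin{equation}\label{blocks}
\Big\|M_{k\Delta}-\sum_{j=1}^kN^{(j)}\Big\|_2\le2\kappa_2\sqrt k.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Let $\hat U$ be the backward solution with $\hat U(t)=\e^g$. The pairing $\la\hat U(s),Z(s)\ra$ does not depend on $s$. By the chaos expansion, its derivative at $(s,y)$ is $\hat U(s,y)Z(s,y)$. Its logarithm $F$ therefore satisfies
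\begin{equation}\label{DF}
D_{s,y}F=\rho[h(s)+\log\hat U(s)](y).
\end{equation}
To justify the chain rule, apply it to $\log(\delta+\cdot)$ and let $\delta\downarrow0$. The derivatives are dominated by the right side of \eqref{DF}. This is square integrable in the stationary case by \eqref{pi}, and then for every $\phi$, since the ratio of two solutions stays between its initial bounds.

Write $\E_g$ for the average over $g$ alone, and put $\hat g=\log\hat U(0,\cdot)-\log\hat U(0,0)$, which has law $\pi$. We have $\E_gF=\Psi(h(t))$. Averaging \eqref{DF} over $g$ and the noise after time $s$ gives $\Phi(h(s))$. Also
\[
F=\log\hat U(0,0)+\log\la\e^\phi,\e^{\hat g}\ra,
\]
so $\E F=\gamma t+\Psi(\phi)$ by time reversal. Now \eqref{CO} yields (1).

Put $N_t=\E_g\log\hat U(0,0)-\gamma t$. Then
\[
M_t-N_t=\E_g\log\la\e^\phi,\e^{\hat g}\ra-\Psi(\phi).
\]
Both terms on the right are within $\omega$ of $\log\la\e^\phi,\e^{\E f}\ra$ in $L^2(\Omega)$. If $\phi$ has law $\pi$, both are within $\kappa_p$ of their common mean in $L^p(\Omega)$. The last bound in \eqref{approx} follows from (1) and $\Psi(h(t))=h(t,0)+\Psi(h(t)-h(t,0))$. This proves (2).

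By (2), $\|M_t\|_2\le\sigma\sqrt t+4\omega$ for \emph{every} $\phi$. Let $q_s=\la\Phi(h(s)),\Phi(h(s))\ra$. In the stationary case, the Markov property gives
\[
\E\Big(\int_0^tq_s\,\d s\Big)^2=2\int_0^t\E\Big[q_s\int_s^tq_r\,\d r\Big]\d s\le2\sigma^2t\,(\sigma\sqrt t+4\omega)^2.
\]
Burkholder's inequality proves (3). Finally, the variables $M_{j\Delta}-M_{(j-1)\Delta}-N^{(j)}$ are martingale differences, so (4) follows from \eqref{approx}.
\end{proof}

\subsection{Moments and Malliavin derivative of the height}

\begin{lemma}\label{lem:omega}
If $u,v\ge0$, then $\omega\le C\sqrt L$. If $u=v<0$, then $\|\sup|f|\|_4\le CL$.
\end{lemma}

\begin{proof}
For $u,v\ge0$ the weight \eqref{pi} is log-concave in $(B,B')$. Such a weight does not increase the centered absolute moments, of order $p\ge1$, of linear functionals of a Gaussian vector \cite[Theorem 5.1]{BrL}. After piecewise linear approximation, this shows that the increment of $f-\E f$ between $x$ and $y$ has $L^p$ norm at most $C|x-y|^{1/2}$. Kolmogorov's criterion and scaling give the first claim.

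Each integral in \eqref{pi} lies between $L\e^{-\osc X}$ and $L\e^{\osc X}$. Hence the normalized weight has $L^2$ norm at most $\e^{CL}$, and $\P(\sup|f|>KL)\le\e^{CL-cK^2L}$ for all $K>0$. This gives the second claim.
\end{proof}

By \eqref{DF}, the stationary Malliavin derivative has the law of $\rho[f+g]$ at every time. For a unit interval $J\subset[0,L]$, put $\zeta_J=\exp\osc_J(f+g)$. Bounding $\int\e^{f+g}$ below by the integral over $J$, or over $[0,1]$, we get
\begin{equation}\label{rho}
\sup_J\rho[f+g]\le\zeta_J\,\zeta_{[0,1]}\min\{1,\e^{(f+g)(x)}\},\qquad x\in J.
\end{equation}

We also need a formula for $\gamma$. Pair a stationary forward solution with a stationary backward solution of parameters $(\theta,-\theta)$. The latter has growth rate $\theta^2/2$ by Lemma \ref{lem:IBP}. Taking expectations of the logarithmic derivative in \eqref{pair}, we obtain
\begin{equation}\label{growth}
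\gamma=\tfrac12\theta^2+\tfrac12(\theta-u)\,\E\rho[f+g_\theta](0)-\tfrac12(\theta+v)\,\E\rho[f+g_\theta](L),
\end{equation}
where $g_\theta$ is an independent Brownian motion with drift $\theta$.

\begin{lemma}\label{lem:HD}
Let $u=-a<0$ and $v>u$. For every $p\ge1$, uniformly in $L$ and $x$,
\begin{equation}\label{deriv}
\kappa_p\le C,\qquad\Big\|\sup_{y\ge x}\rho[f+g](y)\Big\|_p\le C\e^{-cx}.
\end{equation}
Moreover, $\gamma=a^2/2+O(\e^{-cL})$ and $\sigma^2\to a$, and the moments of $(f(L)+aL)/\sqrt L$ converge to those of ${\rm N}(0,1)$.
\end{lemma}

\begin{proof}
The weight \eqref{pi} equals $\e^{-uX(L)}I^{-(u+v)}$, where $I=\int_0^L\e^{X(x)-X(L)}\,\d x$. The first factor gives drift $u$ to $B$ and drift $-u$ to $B'$. Take this drifted law as the reference measure, and let $w=I^{-(u+v)}/\E I^{-(u+v)}$ be the remaining density. Now
\[
I=\int_0^L\e^{\sqrt2\beta(r)-2ar}\,\d r
\]
for a standard Brownian motion $\beta$. The same integral over $[0,1]$ has all negative moments. The integral over $[0,\infty)$ is the reciprocal of a Gamma variable of shape $2a$ \cite{Duf}, so it has moments of every order below $2a$. Since $-(u+v)<2a$, the density $w$ is bounded in $L^q$ for some $q>1$, uniformly in $L$. After decreasing $q$, it is also within $o(1)$ in $L^q$ of a function of the increments of $(B,B')$ on $[L-\sqrt L,L]$.

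Under the reference measure, $f+g$ is a Brownian motion with drift $-2a$. In that case \eqref{deriv} follows from the moment bounds just quoted and from summing \eqref{rho} over unit intervals. H\"older's inequality transfers \eqref{deriv} to $\pi$, and also to the pair $(f,g_u)$. Then \eqref{growth} with $\theta=u$ gives the estimate on $\gamma$.

We have $\sigma^2=\E\la\rho[f+g],\rho[f+g']\ra$, where $g'$ is a third sample. Under the reference measure, this inner product is within $o(1)$ in every $L^p$ of the one computed on $[0,L-\sqrt L]$. By independence of increments, the three densities $w$ change its mean by $o(1)$. Hence $\sigma^2$ has the same limit as for $v=a$, which is $a$ by Lemma \ref{lem:IBP} and \eqref{deriv}. The same argument applies to the powers of $(f(L)+aL)/\sqrt L$.
\end{proof}

Call $(u,v)$ \emph{regular} if $v=-u$, or if $u\le0$ and $v>u$.

\begin{lemma}\label{lem:reg}
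Let $(u,v)$ be regular, let $U$ be a stationary solution, and fix $\eps>0$. Then $\gamma=u^2/2+O(L^{-1/2+\eps})$. For each $0\le s\le t\le L^3$, w.o.p.\ and for all $x,y$,
\begin{align}
|\log U(t,x)-\log U(t,y)-u(x-y)|&\le L^\eps(1+|x-y|^{1/2}),\label{space}\\
|\log U(t,0)-\log U(s,0)-\gamma(t-s)|&\le L^\eps(L+t-s)^{1/2}.\label{time}
\end{align}
If $v=-u$, then $\gamma=u^2/2$, and w.o.p.\ these bounds hold for all such $s,t$ at once.
\end{lemma}

\begin{proof}
In all regular cases, the density $w$ of the previous proof satisfies $\|w\|_q\le CL^C$ for some $q>1$. The only new case is $u=0<v$, where
\[
\E I^{-v}\ge(\e L)^{-v}\,\P\big(\max_{[0,L]}\sqrt2\beta\le1\big)\ge cL^{-v-1/2}.
\]
Thus events that hold w.o.p.\ for Brownian motion with drift $u$ also do so under $\pi$. This gives \eqref{space}.

H\"older's inequality with a large exponent shows similarly that, for all $p$ and $\eps$, we have $\kappa_p\le CL^{1/2+\eps}$ and, by \eqref{rho}, $\|\sup\rho[f+g]\|_p\le CL^\eps$. Since $\la\Phi,\Phi\ra\le\sup\Phi$, Burkholder's inequality gives $\|M_t-M_s\|_p\le CL^\eps\sqrt{t-s}$. Now \eqref{approx} and Markov's inequality yield \eqref{time}.

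It remains to estimate $\gamma$ when $u=0<v$. Use \eqref{growth} with $\theta=-L^{-1/2+\eps/2}$, where we may assume $\eps<1$. By \eqref{rho}, the first expectation is $O(L^{\eps/2})$, and the second decays faster than any power of $L$.

For the last assertion, take a union bound over times in $L^{-1}\mathbb Z$ and apply Lemma \ref{lem:short} between them.
\end{proof}

\section{Asymptotic behavior of the boundary heights and the propagator}\label{sec:asy}

We first show that two attracting boundaries produce independent Brownian motions.

\begin{proposition}\label{pr:FCLT}
Let $M$ be the stationary martingale of Proposition \ref{pr:CO} for parameters $(-a,v)$, where $a>0$ and $v>-a$. Let $M'$ be the one for parameters $(a',-a')$, where $a'>0$. If $L\to\infty$ and $n\to\infty$, then for every $T>0$,
\[
n^{-1/2}(M_{n\bullet},M'_{n\bullet})\xrightarrow{C[0,T]}(\sqrt a\,B_0,\sqrt{a'}\,B_1)\quad\text{in law}.
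\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:HD} applies to $M$, and its mirror image applies to $M'$. By \eqref{deriv} and Burkholder's inequality, $\|M_t-M_s\|_4\le C\sqrt{t-s}$, and likewise for $M'$. This gives tightness. It\^o's isometry and \eqref{deriv} give
\[
|\E[M_tM'_s]|\le C(t\wedge s)\int_0^L\e^{-cy}\e^{-c(L-y)}\,\d y=o(t\wedge s).
\]
Together with Lemma \ref{lem:HD}, this identifies the limiting covariances. Apply \eqref{blocks} with $\Delta=\sqrt n$. Up to an error $O(n^{1/4})$ in $L^2$, the vector $(M_{nt},M'_{nt})$ is the sum of the first $\lfloor t\sqrt n\rfloor$ terms of an i.i.d.\ sequence whose terms have $L^4$ norm $O(n^{1/4})$. Lyapunov's theorem gives convergence of the finite-dimensional distributions.
\end{proof}

The next lemma says that, to precision $o(\sqrt L)$, height fluctuations are carried across the interval at speed $a$.

\begin{lemma}\label{lem:slow}
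Let $u=-a<0$, $v>u$ and $\vartheta=L/a$. A stationary solution $U$ satisfies
\[
\log U(\vartheta,L)-\log U(0,0)=\gamma\vartheta-aL+o_\P(\sqrt L).
\]
\end{lemma}

\begin{proof}
Take $U(0,0)=1$ and let $H=\log U(\vartheta,L)$. The variable $H-\log U(\vartheta,0)$ has the law of $f(L)$. Lemma \ref{lem:HD} and \eqref{approx} give $\E H=\gamma\vartheta-aL+o(\sqrt L)$. They also show that $H-M_\vartheta$ and $M_\vartheta$ both have variance $L+o(L)$. Therefore
\[
\Var H=2\E[HM_\vartheta]+o(L).
\]
By the duality in \eqref{CO}, applied first to $\log(\delta+U(\vartheta,L))$,
\[
\E[HM_\vartheta]=\int_0^\vartheta\E\la Q_s,\Phi(\log U(s))\ra\,\d s,\qquad Q_s(y)=\frac{P_{\vartheta,s}(L,y)U(s,y)}{U(\vartheta,L)}.
\]
Each $Q_s$ is a probability density. In view of \eqref{deriv}, it suffices to show that $\int_0^{\sqrt L}Q_s\to0$ in probability, uniformly over $s\ge\delta L$, for each $\delta>0$.

Let $\lambda=a^2\delta$, and let $\tilde U$ be stationary with parameters $(-a-\lambda,v)$. Its propagator dominates $P$ by Lemma \ref{lem:P}(1). By Lemma \ref{lem:reg}, w.o.p.,
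\[
\int_0^{\sqrt L}Q_s\le\frac{\tilde U(\vartheta,L)}{U(\vartheta,L)}\sup_{y\le\sqrt L}\frac{U(s,y)}{\tilde U(s,y)}
\le\exp\Big\{-\lambda L+\Big(a\lambda+\frac{\lambda^2}2\Big)(\vartheta-s)+o(L)\Big\}.
\]
For $s\ge\delta L$ the exponent is at most $-a^3\delta^2L/2+o(L)$.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $(u,v)$ be regular, $\eps>0$ and $2\le t\le L^3$. Put $e_t=L^\eps(L+t)^{1/2}$ and $u^-=\max(-u,0)$. Then w.o.p.
\[
\gamma t-2u^-L-e_t\le\log P_{t,0}(L,L)\le\gamma t+e_t,\qquad\log P_{t,0}(0,L)\le\gamma t-|u|L+e_t.
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:reg} with a smaller $\eps$. Let $U,\hat U$ be stationary on $[0,t]$. By \eqref{space}, the density $U(0,\cdot)\hat U(0,\cdot)/\la U,\hat U\ra$ takes the value $\exp(-2u^-L+o(e_t))$ at $L$. The first and third bounds now follow from \eqref{sandwich}, \eqref{space} and \eqref{time}.

For the second bound, the conditional expectation of $P_{t,0}(x,L)$ given the noise after time $1$ is
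\begin{equation}\label{cond}
\int_0^LP_{t,1}(x,y)G_1(y,L)\,\d y\le U(t,x)\sup_y\frac{G_1(y,L)}{U(1,y)}.
\end{equation}
For $x=L$ the right side is at most $\exp(\gamma t+e_t/2)$ w.o.p., by \eqref{gauss}, \eqref{space} and \eqref{time}. The conditional Markov inequality completes the proof.
\end{proof}

For the rest of this section $u=v=-a<0$. Fix $T>0$, work on the time interval $[0,TL^2]$, and put
\[
R=L^{3/2},\qquad\cE=L^{4/5},\qquad P^{(0)}=P^{-a,a},\qquad P^{(1)}=P^{a,-a},\qquad i'=1-i.
\]
Let $V_i,\hat V_i$ be stationary forward and backward solutions for $P^{(i)}$, multiplied by constants so that $V_i(0,x_i)=1$ and $\la V_i,\hat V_i\ra=1$. Set
\[
W_i(t)=\log V_i(t,x_i)-a^2t/2.
\]

Let $\mathcal G$ be the event that the following two properties hold. First, \eqref{space} and \eqref{time} hold at all times, with $\eps=1/20$, for $V_0,V_1$. They also hold, in reversed time, for $\hat V_0,\hat V_1$ and for stationary backward solutions with parameters $\pm(2a,-2a)$. Second, on each block $[jR,(j+1)R]$, the cross ratios $\chi$ of $P^{(0)}$ and $P^{(1)}$, defined in \eqref{chi}, are at least $1/2$.

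The event $\mathcal G$ holds w.o.p. Indeed, for $P^{(0)}$, \eqref{sync} and Lemma \ref{lem:corner} give
\[
1-\chi\le\frac{P^{0,a}_{R,0}(L,L)}{P^{-a,a}_{R,0}(L,L)}\le\frac{P^{0,0}_{R,0}(L,L)}{P^{-a,a}_{R,0}(L,L)}\le\exp(-a^2R/2+2aL+C\cE),
\]
and $P^{(1)}$ is the mirror image.

On $\mathcal G$, each $W_i$ varies by $O(\cE)$ over any time interval of length $4R$. Since $V_i\hat V_i$ has integral one, \eqref{space} gives
\begin{equation}\label{wall}
\log\big(V_i(t,x_i)\hat V_i(t,x_i)\big)=O(L^{1/10}),
\end{equation}
and then
\begin{equation}\label{shape}
\begin{aligned}
\log V_i(t,x)&=a^2t/2+W_i(t)-a|x-x_i|+O(\cE),\\
\log\hat V_i(t,x)&=-a^2t/2-W_i(t)-a|x-x_i|+O(\cE).
\end{aligned}
\end{equation}
Suppose that $[s,t]$ contains a block and that $\psi>0$. By Lemma \ref{lem:P}(2), the maximum of $P^{(i)}_{t,s}\psi/V_i(t)$ is at most twice its minimum. Its average against $V_i(t)\hat V_i(t)$ is $\la\hat V_i(s),\psi\ra$. Hence
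\begin{equation}\label{rank}
\tfrac12\la\hat V_i(s),\psi\ra V_i(t)\le P^{(i)}_{t,s}\psi\le2\la\hat V_i(s),\psi\ra V_i(t).
\end{equation}

For any solution $Z$ with parameters $(-a,-a)$, define
\[
k_i(t)=\la\hat V_i(t),Z(t)\ra,\qquad K_i=\log k_i,\qquad\Lambda_i=K_{i'}+W_{i'}-W_i-aL.
\]
By \eqref{pair},
\begin{equation}\label{flux}
\frac{\d}{\d t}k_i(t)=a\,\hat V_i(t,x_{i'})Z(t,x_{i'})\ge0.
\end{equation}
The next proposition reduces the dynamics of $Z$ to these two functions.

\begin{proposition}\label{pr:two}
On $\mathcal G$, for every solution $Z$ and $i=0,1$,
\begin{gather}
\tfrac12k_i(t-2R)V_i(t,x)\le Z(t,x)\le4k_0(t)V_0(t,x)+4k_1(t)V_1(t,x)\qquad(t\ge2R),\label{two}\\
k_i(t)-k_i(s)\le\e^{\Lambda_i(t)+C\cE}\qquad(0\le t-s\le1),\label{incr}\\
K_i(t)=\max\Big\{K_i(0),\ \sup_{s\le t}\Lambda_i(s)\Big\}+O(\cE).\label{sko}
\end{gather}
\end{proposition}

\begin{proof}
The lower bound in \eqref{two} follows from $P\ge P^{(i)}$ and \eqref{rank}.

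For the upper bound, \eqref{sandwich} and its mirror image give $P^{(i)}_{t,s}(x_i,x_{i'})\le V_i(t,x_i)\hat V_i(s,x_{i'})$. For $t\ge R$, we deduce from \eqref{duhamel}, \eqref{rank} and \eqref{flux} that
\begin{equation}\label{atwall}
Z(t,x_i)=(P^{(i)}_{t,0}Z(0))(x_i)+a\int_0^tP^{(i)}_{t,s}(x_i,x_{i'})Z(s,x_{i'})\,\d s\le2k_i(t)V_i(t,x_i).
\end{equation}
Next apply \eqref{duhamel} with reference parameters $(a,a)$, to $Z$ and to $V_i$:
\begin{align*}
Z(t,x)&=(P^{a,a}_{t,R}Z(R))(x)+a\sum_i\int_R^tP^{a,a}_{t,s}(x,x_i)Z(s,x_i)\,\d s,\\
V_i(t,x)&\ge a\int_R^tP^{a,a}_{t,s}(x,x_i)V_i(s,x_i)\,\d s.
\end{align*}
By \eqref{atwall} and the monotonicity of $k_i$, the sum contributes at most $2\sum_ik_i(t)V_i(t,x)$. Since $P^{a,a}\le P^{(0)}$, the first term is at most $2k_0(R)V_0(t,x)$ for $t\ge2R$. This proves \eqref{two}.

We prove \eqref{incr} for $i=0$; the other case is symmetric. Let $\hat Y$ be the stationary backward solution with parameters $(2a,-2a)$, scaled so that $\hat Y(t,L)=\hat V_1(t,L)$. On $[s,t]$ we have $\hat Y\le\e^{C\cE}\hat V_1$ everywhere, and $\hat Y\ge\e^{-C\cE}\hat V_1$ at $x=L$. Integrating \eqref{pair} and using $\la\hat Y(t),Z(t)\ra\ge0$, we get
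\[
\frac a2\int_s^t(\hat YZ)(r,L)\,\d r\le\la\hat Y(s),Z(s)\ra+\frac{3a}2\int_s^t(\hat YZ)(r,0)\,\d r.
\]
By \eqref{flux} for $k_1$, the right side is at most $\e^{C\cE}k_1(t)$. By \eqref{shape},
\[
\hat V_0(r,L)\le\e^{W_1(t)-W_0(t)-aL+C\cE}\,\hat Y(r,L),\qquad r\in[s,t].
\]
Now \eqref{flux} for $k_0$ gives \eqref{incr}.

Summing \eqref{incr} over at most $TL^2+1$ intervals gives the upper bound in \eqref{sko}. For the lower bound, \eqref{shape} implies that $\hat V_i\ge\e^{W_{i'}-W_i-aL-C\cE}\hat V_{i'}$ pointwise. Thus $K_i\ge\Lambda_i-C\cE$ at all times, and $K_i$ is nondecreasing.
\end{proof}

\section{Proof of Theorems \ref{th:shock}, \ref{th:CLT} and \ref{th:mix}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:shock}]
On $\mathcal G$, Proposition \ref{pr:CO}(1) and \eqref{shape} show that $W_i$ is uniformly within $O(\cE)$ of the martingale associated with $V_i$. By Proposition \ref{pr:FCLT}, $L^{-1}(W_0,W_1)(L^2\bullet)$ converges to $\sqrt a(B_0,B_1)$. By \eqref{shape} and \eqref{init}, $K_i(0)/L\to y_i$ jointly with it, and $(y_0,y_1)$ is independent of $(B_0,B_1)$. Using Skorokhod's representation, we may assume that these limits are almost sure and that $\mathcal G$ holds for large $L$.

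Put $\bar K_i(t)=K_i(L^2t)/L$ and $\beta_i=\sqrt a(B_{i'}-B_i)$. Then \eqref{sko} reads
\begin{equation}\label{sko2}
\bar K_i(t)=\max\Big\{y_i,\ \sup_{s\le t}[\bar K_{i'}(s)+\beta_i(s)-a]\Big\}+o(1),
\end{equation}
uniformly on $[0,T]$. By Skorokhod's reflection lemma, the functions $y_i+\ell_i$ satisfy the same equations without error.

Divide $[0,T]$ into finitely many intervals $[t_j,t_{j+1}]$ on which $\osc\beta_0\le a$. For $t$ in such an interval, \eqref{sko2} remains true with $y_i$ replaced by $\bar K_i(t_j)$ and the supremum restricted to $[t_j,t]$. Substitute the equation for $\bar K_{i'}$ into the one for $\bar K_i$. The terms that contain two suprema have the form
\[
\bar K_i(r)-\beta_i(r)+\beta_i(s)-2a\le\bar K_i(t)-a,\qquad t_j\le r\le s\le t,
\]
so they cannot attain the maximum when $L$ is large. Hence
\[
\bar K_i(t)=\max\Big\{\bar K_i(t_j),\ \bar K_{i'}(t_j)-a+\sup_{[t_j,t]}\beta_i\Big\}+o(1).
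\]
The same recursion holds exactly for $y_i+\ell_i$. By induction on $j$, $\bar K_i\to y_i+\ell_i$ uniformly, that is,
\begin{equation}\label{KW}
L^{-1}(K_i+W_i)(L^2\bullet)\to Y_i\quad\text{uniformly on }[0,T].
\end{equation}
Since $\ell_i$ is continuous and $R=o(L^2)$, we also have $K_i(t)-K_i(t-2R)=o(L)$ uniformly. Now \eqref{two} and \eqref{shape} give \eqref{limit}. The description of $S$ follows from \eqref{Y}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:CLT}]
The existence of $\sigma_L^2$ follows from \eqref{approx}, and the first limit in \eqref{sigma} is part of Lemma \ref{lem:HD}.

\smallskip\noindent\emph{The diffusion constant on the coexistence line.}
By Lemma \ref{lem:omega}, the vectors in \eqref{init} are bounded in $L^4$. Pass to a subsequence along which they converge in law. Fix $T\ge1$. By Theorem \ref{th:shock},
\[
X_L:=\frac{h(L^2T,0)-a^2L^2T/2}{L}\to Y_0(T)\quad\text{in law}.
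\]
Proposition \ref{pr:CO} and the bound $\omega\le CL$ give
\begin{equation}\label{XL}
|\sqrt{\Var X_L}-\sigma_L\sqrt T|\le C,\qquad\|X_L-\E X_L\|_4\le C(1+\sqrt{\Var X_L}),
\end{equation}
with $C$ independent of $T$. If $\Var X_L$ were unbounded, the Paley--Zygmund inequality would contradict the tightness of the difference of two independent copies of $X_L$. So that difference is bounded in $L^4$, and $\Var X_L\to\Var Y_0(T)$.

Recall that $\ell_0$ grows only when $S=0$, and $\ell_1$ only when $S=1$. It\^o's formula gives
\[
\d\Big(\frac{Y_0+Y_1}2+\frac{(Y_0-Y_1)^2}{4a}\Big)=\frac{\d t}2+\sqrt a\,\big(S\,\d B_0+(1-S)\,\d B_1\big).
\]
The process on the left is within a constant of $Y_0$. The law of $S$ converges exponentially fast to the uniform law, under which $S^2+(1-S)^2$ has mean $2/3$. Therefore $\sqrt{\Var Y_0(T)}=\sqrt{2aT/3}+O(1)$. Inserting this in \eqref{XL} and letting $T\to\infty$ proves that $\sigma_L^2\to2a/3$.

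\smallskip\noindent\emph{The normal approximation.}
Write $\tau=\tau_L$. We claim that in all three cases
\begin{equation}\label{input}
\kappa_4\le C\sigma\sqrt\tau,\qquad\|M_\Delta\|_4\le C\sigma\sqrt\Delta\quad\text{for }\Delta\ge\tau.
\end{equation}
When $u<0$, $\sigma$ is bounded below, by \eqref{sigma} and $\sigma^2\ge1/L$. In the high/low density phase, \eqref{input} then follows from \eqref{deriv} and Burkholder's inequality. In the other two cases Lemma \ref{lem:omega} gives $\omega\le C\sigma\sqrt\tau$, and we apply Proposition \ref{pr:CO}(3).

The variance estimate follows from \eqref{approx} and \eqref{input}. It also settles \eqref{rate} when $t/\tau$ is bounded. For $t/\tau$ large, take $k=\lfloor\sqrt{t/\tau}\rfloor$ and $\Delta=t/k$. By \eqref{approx} and \eqref{input},
\[
\big|\|N_\Delta\|_2-\sigma\sqrt\Delta\big|\le2\kappa_2\le\tfrac12\sigma\sqrt\Delta,\qquad\|N_\Delta\|_3\le C\sigma\sqrt\Delta.
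\]
Stein's bound for i.i.d.\ sums \cite[Chapter 3]{CGS} gives
\[
d_{\rm W}\Big(\sum_{j=1}^kN^{(j)},\,{\rm N}(0,k\|N_\Delta\|_2^2)\Big)\le\frac{3\|N_\Delta\|_3^3}{\|N_\Delta\|_2^2}\le C\sigma\sqrt\Delta.
\]
By \eqref{approx} and \eqref{blocks}, replacing the sum by $h(t,0)-\gamma t$ and the variance by $\sigma^2t$ costs at most $6\kappa_2\sqrt k$. After division by $\sigma\sqrt t$, the total is at most $Ck^{-1/2}+C\sqrt{k\tau/t}$. This proves \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mix}]
We begin with two general observations. Drive an arbitrary solution and a stationary one by the same noise up to time $t$, and then apply Lemma \ref{lem:TV} for one unit of time. By Lemma \ref{lem:P}(2), for $L\ge2$,
\begin{equation}\label{upper}
d_L(t+1)\le\P\big(1-\chi(P_{t,0})>1/L\big)+L^{-1/2}.
\end{equation}
Also, $P_{1,0}(\cdot,L)$ is continuous and positive. Hence $d_L(t-1)$ bounds the distance between $\pi$ and the law of the profile of $\log P_{t,0}(\cdot,L)$.

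\smallskip\noindent\emph{Proof of (1).}
The pairs $(u,v)$ and $(b,v)$ are regular, and $P':=P^{b,v}\le P$. Let $t$ be of order $L$. By Lemmas \ref{lem:reg} and \ref{lem:corner}, the following hold w.o.p., up to errors $O(L^{1/2+\eps/2})$:
\[
\log P'_{t,0}(L,L)=\frac{b^2t}2,\qquad\log P_{t,0}(L,L)\ge\frac{a^2t}2-2aL,\qquad\log P_{t,0}(0,L)\le\frac{a^2t}2-aL.
\]
Since $(a^2-b^2)t_L/2=2aL$, \eqref{sync} gives
\[
1-\chi(P_{t,0})\le\exp\big\{-\tfrac12(a^2-b^2)(t-t_L)+CL^{1/2+\eps/2}\big\}.
\]
With \eqref{upper}, this proves the second limit. On the other hand,
\[
\log\frac{P_{t,0}(L,L)}{P_{t,0}(0,L)}\ge-aL+\tfrac12(a^2-b^2)(t_L-t)-CL^{1/2+\eps/2},
\]
whereas $f(L)=-aL+O_\P(\sqrt L)$ under $\pi$. This proves the first limit.

\smallskip\noindent\emph{Proof of (2).}
Now $P'=P^{b,-b}$ with $b>0$. Let $t=t_L+zs_L+O(1)$ and $\vartheta=L/a$, and note that $t_L>4\vartheta$. Let $U,\hat U$ be stationary for $P$ on $[0,t]$, scaled so that $\la U,\hat U\ra=1$. Let $V$ be stationary for $P'$, scaled so that $V(0,L)=1$. Put
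\[
A(x)=U(t,x)\hat U(0,L),\qquad\Gamma=\log A(L)-\log V(t,L).
\]
By \eqref{sandwich} and \eqref{split},
\begin{equation}\label{compete}
P_{t,0}(L,L)\ge\max\{A(L),P'_{t,0}(L,L)\},\qquad P_{t,0}(x,L)\le A(x)+P'_{t,0}(x,L).
\end{equation}
Apply \eqref{sandwich} and \eqref{cond} to $P'$. By the mirror image of Lemma \ref{lem:HD} and \eqref{gauss}, for any deterministic $x$,
\begin{equation}\label{right}
\log P'_{t,0}(L,L)\ge\log V(t,L)-O_\P(1),\qquad\log P'_{t,0}(x,L)\le\log V(t,x)+O_\P(1).
\end{equation}

We next find the limit law of $\Gamma$. Apply Lemma \ref{lem:slow} to $U$ on $[t-\vartheta,t]$ and to $\hat U$ on $[0,\vartheta]$. Since $\log(U\hat U)(\vartheta,0)=O_\P(1)$,
\[
\log A(L)=\log U(t-\vartheta,0)-\log U(\vartheta,0)+2\gamma\vartheta-2aL+o_\P(\sqrt L).
\]
Let $M,M'$ be the martingales of $U,V$. By \eqref{approx}, Lemma \ref{lem:HD} and their mirror images,
\[
\Gamma=\tfrac12(a^2-b^2)zs_L+M_{t-\vartheta}-M_\vartheta-M'_t+o_\P(\sqrt L).
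\]
By Proposition \ref{pr:FCLT}, the martingale part is asymptotically normal with variance
\[
a(t_L-2\vartheta)+bt_L=\frac{2(a+b)}{a-b}L=\tfrac14(a^2-b^2)^2s_L^2.
\]
Thus $2\Gamma/[(a^2-b^2)s_L]\to{\rm N}(z,1)$ in law.

Fix $\delta>0$. On $\{\Gamma>\delta\sqrt L\}$, the bounds \eqref{sync}, \eqref{compete} and \eqref{right} give $1-\chi(P_{t,0})\le1/L$, outside an event of probability $o(1)$. Hence
\[
d_L(t+1)\le\P(\Gamma\le\delta\sqrt L)+o(1).
\]
For the lower bound take $x=L-L^{1/4}$. Then
\[
\log\frac{A(x)}{A(L)}=(a+o_\P(1))L^{1/4},\qquad\log\frac{V(t,x)}{V(t,L)}=-(b+o_\P(1))L^{1/4}.
\]
On $\{\Gamma<-\delta\sqrt L\}$, \eqref{compete} and \eqref{right} therefore give $P_{t,0}(x,L)<P_{t,0}(L,L)$, outside an event of probability $o(1)$. Under $\pi$, the event $f(x)<f(L)$ has probability $o(1)$ by \eqref{space}. Hence
\[
d_L(t-1)\ge\P(\Gamma<-\delta\sqrt L)-o(1).
\]
Letting $\delta\downarrow0$ proves (2).

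\smallskip\noindent\emph{Proof of (3).}
The transition density of $S$ is $q_t(y-x)+q_t(y+x)$, where $q_t$ is the heat kernel with variance $t/(2a)$ on the circle of length $2$. By the triangle inequality, its distance to the uniform law is largest for $x\in\{0,1\}$, and there it equals $d(t)$.

Consider the statistic
\[
S_L=\frac12+\frac{h(\cdot,0)-h(\cdot,L)}{2aL},
\]
which depends only on the profile. Under $\pi$ it converges to the uniform law. To see this, apply Theorem \ref{th:shock} along subsequences with stationary data, and let the macroscopic time tend to infinity. For the initial height $-ax$ we have $S(0)=1$. Since total variation distance is lower semicontinuous under weak convergence, $\liminf d_L(L^2t)\ge d(t)$.

For the upper bound, take any sequence of initial data. After normalizing and passing to a subsequence, we may assume \eqref{init}. Fix $\delta\in(0,t)$. We couple this solution $h^1$ with a stationary solution $h^2$ in three steps.

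\smallskip\noindent\textbf{Step 1.}
At time $(t-\delta)L^2$, couple the profiles so that $(S_L^1,S_L^2)$ converges in law to a maximal coupling of the two limit laws. The limits are equal, and lie in $(0,1)$, with probability at least $1-d(t-\delta)$. Restart the clock, recenter both heights at $x=0$, and continue with independent noises. By \eqref{limit} the new data satisfy \eqref{init}. So $(S^1_L,S^2_L)(L^2\bullet)$ converges to a pair of reflected Brownian motions, started from the coupled positions and conditionally independent given them.

For $\lambda>0$, let $\varrho$ be the first time after $\lambda L^2$ at which $S^1_L=S_L^2\in[\lambda,1-\lambda]$. The difference of two independent Brownian motions from the same point changes sign at arbitrarily small times, and $S_L^1,S_L^2$ are continuous. Therefore
\begin{equation}\label{meet}
\liminf_{\lambda\downarrow0}\liminf_{L\to\infty}\P(\varrho\le\delta L^2/2)\ge1-d(t-\delta).
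\end{equation}

\smallskip\noindent\textbf{Step 2.}
After the stopping time $\varrho$, drive both copies by the same noise. Each copy is still driven by a white noise. Construct $V_i,\hat V_i,k_i$ for each copy on $[0,\delta L^2]$, using the same terminal data for both. We work on $\{\varrho\le\delta L^2/2\}$ and discard events of probability $o(1)$.

For either copy, \eqref{KW} and \eqref{limit} show that
\[
\Lambda_i\le K_i-a\lambda L\qquad\text{on }[\varrho-2R,\varrho+2R],\quad i=0,1.
\]
By \eqref{incr}, $k_i$ changes by a factor of at most $2$ on this interval. Write $\asymp$ for equality up to bounded factors. For $s\in\{\varrho,\varrho+2R\}$, \eqref{two} and \eqref{shape} give
\begin{equation}\label{bulk}
Z(s,x_i)\asymp k_i(\varrho)V_i(s,x_i),\qquad Z(s,x)\asymp\sum_iZ(s,x_i)\frac{V_i(s,x)}{V_i(s,x_i)}.
\end{equation}
By \eqref{wall} and the first relation in \eqref{bulk},
\[
\log\frac{Z(\varrho+2R,x_i)}{Z(\varrho,x_i)}=\log\frac{\hat V_i(\varrho,x_i)}{\hat V_i(\varrho+2R,x_i)}+O(L^{1/10}).
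\]
The ratio on the right is the same for the two copies, because their noises agree after $\varrho$. At time $\varrho$, the difference $h^1-h^2$ takes the same value at $0$ and at $L$. Hence these two values differ by $O(L^{1/10})$ at time $\varrho+2R$. At that time, \eqref{rank} shows that the functions $V_i(\cdot,x)/V_i(\cdot,x_i)$ of the two copies agree up to bounded factors. The second relation in \eqref{bulk} now gives
\[
\osc(h^1-h^2)\le CL^{1/10}\quad\text{at time }\varrho+2R.
\]

\smallskip\noindent\textbf{Step 3.}
The oscillation cannot increase under a common noise, so the same bound holds at time $3\delta L^2/4$. Apply Lemma \ref{lem:TV} over the remaining time $\delta L^2/4$. The conditional distance between the two profiles is then $O(L^{-2/5})$. By \eqref{meet}, $\limsup d_L(L^2t)\le d(t-\delta)$. Letting $\delta\downarrow0$ proves (3).
\end{proof}

\appendix
\section{Appendix}

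Here we prove the facts about the propagator that were used above. For a positive kernel $P$ on $[0,L]^2$, define the cross ratio
\begin{equation}\label{chi}
\chi(P)=\frac{P(0,L)P(L,0)}{P(0,0)P(L,L)}.
\end{equation}
Identity \eqref{duhamel} below holds almost surely for fixed arguments. Every consequence that we draw from it is a relation between continuous functions, and so holds for all arguments at once.

\begin{lemma}\label{lem:P}
Let $s<t$, $P=P^{u,v}$ and $P'=P^{u',v'}$. Put $c_0=(u'-u)/2$ and $c_1=(v'-v)/2$.
\begin{itemize}
\item[(1)] Change of boundary parameters. We have
\begin{equation}\label{duhamel}
P_{t,s}(x,y)=P'_{t,s}(x,y)+\sum_{i=0,1}c_i\int_s^tP'_{t,r}(x,x_i)P_{r,s}(x_i,y)\,\d r.
\end{equation}
In particular, $P^{u,v}$ is nonincreasing in $u$ and $v$. If $Z$ is a forward solution for $P$ and $\hat Z$ is a backward solution for $P'$, then
\begin{equation}\label{pair}
\frac{\d}{\d r}\la\hat Z(r),Z(r)\ra=\sum_{i=0,1}c_i\,\hat Z(r,x_i)Z(r,x_i).
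\end{equation}
\item[(2)] Total positivity. If $x\le x'$ and $y\le y'$, then $P_{t,s}(x,y)P_{t,s}(x',y')\ge P_{t,s}(x,y')P_{t,s}(x',y)$. Moreover, for positive $\psi_1,\psi_2$,
\[
\osc\log(P_{t,s}\psi_1/P_{t,s}\psi_2)\le-\log\chi(P_{t,s}).
\]
\item[(3)] If $U,\hat U$ are forward and backward solutions for $P$, then
\begin{equation}\label{sandwich}
\frac{P_{t,s}(0,L)}{U(t,0)}\le\frac{\hat U(s,L)}{\la U,\hat U\ra}\le\frac{P_{t,s}(L,L)}{U(t,L)}.
\end{equation}
\item[(4)] If $u'\ge u$, $v'=v$ and $U$ is a forward solution for $P$, then
\begin{gather}
P_{t,s}(x,L)\le P'_{t,s}(x,L)+\frac{P_{t,s}(0,L)}{U(t,0)}\,U(t,x),\label{split}\\
1-\chi(P_{t,s})\le P'_{t,s}(L,L)/P_{t,s}(L,L).\label{sync}
\end{gather}
\end{itemize}
\end{lemma}

Part (4) expresses the fact that a path which reaches the boundary has met every path on that side of it. The same geometric fact is used for geodesics in \cite{ES}.

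\begin{proof}
(1) For the deterministic kernels $G,G'$, identity \eqref{duhamel} is Green's formula. The $n$th chaos kernel of $P$ is a product of $n+1$ factors $G$, and that of $P'$ is a product of factors $G'$. Write their difference as the telescoping sum of the terms $G'\cdots G'(G-G')G\cdots G$, with the primes at the later times, and insert Green's formula. Multiple integrals over disjoint time intervals multiply without contractions, so the result is the $n$th chaos kernel of the sum in \eqref{duhamel}. The time integral converges in $L^2$, because its two factors are independent and $\|P_{t,s}(x,y)\|_2=O((t-s)^{-1/2})$ on bounded time intervals. Integrating \eqref{duhamel} against $\hat Z(t,x)Z(s,y)$ gives \eqref{pair}.

(2) Mollify the noise in space. By the Feynman--Kac formula, the propagator becomes the transition density of reflected Brownian motion, weighted by a positive multiplicative functional. Exchanging two paths at their first meeting preserves the product of their weights, and the inequality follows as in Karlin and McGregor \cite{KM}. Mollification is a contraction on each chaos kernel and converges strongly to the identity. So the propagators converge in $L^2$, and the inequality persists.

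Thus $\log P_{t,s}$ has nonnegative increments over rectangles, and each is at most the increment $-\log\chi$ over $[0,L]^2$. Hence
\[
P_{t,s}(x,y)P_{t,s}(x',y')\le\chi^{-1}P_{t,s}(x,y')P_{t,s}(x',y)
\]
for all arguments. Integration against $\psi_1(y)\psi_2(y')$ gives the second claim.

(3) By (2), the function $x\mapsto P_{t,s}(x,L)/U(t,x)$ is nondecreasing. Its average against the density $U(t)\hat U(t)/\la U,\hat U\ra$ is the middle term of \eqref{sandwich}.

(4) By the same monotonicity, $m(r)=P_{r,s}(0,L)/U(r,0)$ is the minimum of a ratio of two solutions. It is therefore nondecreasing in $r$. Applying \eqref{duhamel} to $P_{\cdot,s}(\cdot,L)$ and then to $U$, we obtain
\[
P_{t,s}(x,L)-P'_{t,s}(x,L)=c_0\int_s^tP'_{t,r}(x,0)\,m(r)U(r,0)\,\d r\le m(t)U(t,x).
\]
This is \eqref{split}. The argument also applies to $U=P_{\cdot,s}(\cdot,0)$. With this choice and $x=L$, division by $P_{t,s}(L,L)$ gives \eqref{sync}.
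\end{proof}

The next lemma is an instance of coupling by change of measure, in the sense of \cite{ATW}.

\begin{lemma}\label{lem:TV}
If two initial heights satisfy $\osc(\phi_1-\phi_2)\le m$, then the laws of the profiles at time $t$ are within $\frac m2\sqrt{L/t}$ in total variation.
\end{lemma}

\begin{proof}
We may assume that $m>0$ and, after adding a constant, that $0\le\phi_2-\phi_1\le m$. Under a common noise, $1\le Z_2/Z_1\le\e^m$ at all times. Let $\alpha(s)=(\e^{ms/t}-1)/(\e^m-1)$ and $\tilde Z=Z_1+\alpha(Z_2-Z_1)$. Then $\tilde Z(0)=Z_1(0)$ and $\tilde Z(t)=Z_2(t)$. By linearity, $\tilde Z$ solves \eqref{PAM} with $\eta$ replaced by $\eta+\xi$, where the adapted drift $\xi$ satisfies
\[
0\le\xi=\frac{\alpha'(Z_2-Z_1)}{\tilde Z}\le\frac{\alpha'(\e^m-1)}{1+\alpha(\e^m-1)}=\frac mt.
\]
By Girsanov's theorem, $\eta+\xi$ is a white noise under a measure whose relative entropy is at most $m^2L/(2t)$. Under that measure $Z_2(t)$ has the original law of $Z_1(t)$. Pinsker's inequality gives the claim.
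\end{proof}

The growth rate in the next lemma is known, and both quantities are among those computed in \cite{BL25}. We include a direct proof by Gaussian integration by parts, a technique used for related identities in \cite{GQ,GT}.

\begin{lemma}\label{lem:IBP}
If $(u,v)=(\theta,-\theta)$, then $\gamma=\theta^2/2$ and $\sigma^2=-\theta+\E\rho[f+g](L)$.
\end{lemma}

\begin{proof}
Let $(X_1,X_2)$ be a Brownian motion with drift $(\mu,\mu)$ and covariance matrix $(c_{jk})$. Put $\rho_j=\rho[X_j]$ and $F_j(x)=\int_0^x\rho_j$. We claim that, for any polynomial $\psi=\psi(F_1,F_2)$,
\begin{equation}\label{IBP}
\E\Big([\psi\rho_1]_0^L-\int_0^L\rho_1\,\d\psi\Big)=\E\int_0^L\Big(\mu\psi+c_{11}(F_1-\tfrac12)\psi-\sum_jc_{1j}F_j(1-F_j)\partial_j\psi\Big)\d F_1.
\end{equation}
Extend $X_j$ to $\R$ and convolve it with a smooth even approximate identity. The left side becomes $\E\int\psi\rho_1X_1'\,\d x$. The covariance of $X_1'(x)$ with $X_j(y)-X_j(x)$ is bounded, vanishes at $y=x$, and tends to $\frac12c_{1j}\operatorname{sgn}(y-x)$. In this limiting direction, $\log\rho_1(x)$ has derivative $c_{11}(F_1(x)-\frac12)$, and $F_j(x)$ has derivative $-c_{1j}F_j(x)(1-F_j(x))$. Gaussian integration by parts and dominated convergence prove \eqref{IBP}.

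The choice $\psi=1$ gives $\E[\rho_1(L)-\rho_1(0)]=\mu$. For $X_1=f$, the choice $\psi=F_1-\frac12$ gives
\[
\tfrac12\E[\rho_1(L)+\rho_1(0)]-\E\la\rho_1,\rho_1\ra=\tfrac1{12}-\tfrac16=-\tfrac1{12}.
\]
It\^o's formula for $\log\la1,Z(t)\ra$, with the boundary conditions in \eqref{PAM}, now yields
\[
\gamma=\tfrac1{24}+\tfrac\theta2\E[\rho_1(L)-\rho_1(0)]+\tfrac14\E[\rho_1(L)+\rho_1(0)]-\tfrac12\E\la\rho_1,\rho_1\ra=\tfrac12\theta^2.
\]

Next take $X_1=f+g$ and $X_2=f+g'$, so that $\mu=2\theta$, $c_{11}=2$ and $c_{12}=1$. With $\psi=1-F_2$, \eqref{IBP} becomes
\[
\sigma^2-\E\rho_1(0)=\E\int_0^L\big[2\theta(1-F_2)+(2F_1-1)(1-F_2)+F_2(1-F_2)\big]\d F_1.
\]
By exchangeability, the first term contributes $\theta$. Integration by parts turns the second into $-\E\int F_1(1-F_1)\,\d F_2$, which cancels the third. Hence $\sigma^2=\E\rho_1(0)+\theta=\E\rho_1(L)-\theta$.
\end{proof}

For short times we use the classical bounds on the Robin heat kernel. Uniformly for $L\ge1$, $0<t\le1$ and $j+k\le1$,
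\begin{equation}\label{gauss}
|\partial_t^j\partial_x^kG_t(x,y)|\le Ct^{-(1+k+2j)/2}\e^{-c(x-y)^2/t},\qquad\Big|\int_0^LG_t(x,y)\,\d y-1\Big|\le C\sqrt t.
\end{equation}

\begin{lemma}\label{lem:short}
Let $v=-u$ and let $V$ be stationary. Then w.o.p.\ $\frac12\le V(t,x)/V(0,x)\le2$ for all $t\le1/L$ and $x\in[0,L]$.
\end{lemma}

\begin{proof}
Fix a unit interval $J\subset[0,L]$ and $z\in J$, and put $\tilde V=V/V(0,z)$. Its initial datum is a geometric Brownian motion, so for $|y-y'|\le1$,
\[
\|\tilde V(0,y)\|_p\le C\e^{C|y-z|},\qquad\|\tilde V(0,y)-\tilde V(0,y')\|_p\le C\e^{C|y-z|}|y-y'|^{1/2}.
\]
Picard iteration in \eqref{mild}, with Burkholder's inequality and \eqref{gauss}, gives $\|\tilde V(t,y)\|_p\le C\e^{C|y-z|}$ for $t\le1$, uniformly in $L$, as in \cite[Section 2.3]{Pu}. Inserting this bound in \eqref{mild} and using \eqref{gauss} again, we get
\[
\|\tilde V(t,x)-\tilde V(t',x')\|_p\le C\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big)\qquad\text{on }[0,1]\times J.
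\]
By Kolmogorov's criterion, the H\"older norm of order $1/5$ of $\tilde V$ on this set has bounded moments of every order. So does $\sup_J1/\tilde V(0,\cdot)$. Hence
\[
\Big\|\sup_{t\le1/L,\ x\in J}\big|V(t,x)/V(0,x)-1\big|\Big\|_p\le CL^{-1/5}.
\]
Markov's inequality and a union bound over $J$ prove the lemma.
\end{proof}

\end{document}
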